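\documentclass[reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\bn}{\mathbf n}
\newcommand{\bA}{\mathbf A}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[De Giorgi's conjecture for the free boundary Allen--Cahn problem]{The De Giorgi and Stable De Giorgi Conjectures for the Free Boundary Allen--Cahn Problem}
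\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stable solutions, De Giorgi conjecture, free boundary problems, minimal hypersurfaces}
\subjclass[2020]{35R35, 35B35, 35B08, 53A10}

\begin{document}

\begin{abstract}
We prove that global classical stable solutions of the free boundary Allen--Cahn problem in $\R^n$ are one-dimensional for $n\le7$, and that monotone solutions are one-dimensional for $n\le 8$. Both ranges are optimal. No assumption is made on the growth of the energy or on limits at infinity. Chan, Fern\'andez-Real, Figalli, and Serra had proved these statements for $n\le3$ and $n\le4$, respectively.

In this model transition layers do not interact, and stability does not bound the energy density. We show instead that a non-flat solution must carry an unbounded number of tilted layers, that close layers stay close at all larger scales, and that this forces two families of layers to cross. The proof uses the stable Bernstein theorem in $\R^7$ of Hong, Li, and Wang. It does not use the classification of stable solutions of the Bernoulli problem, which fails in dimension seven.
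\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At large scales, the interfaces of a phase transition are expected to behave like minimal hypersurfaces, and to be rigid in the same dimensions. For energy minimizers this has long been understood. Stable critical points are harder, since they may have many layers, joined by necks at the scale of the transition. This paper settles the rigidity question for the Allen--Cahn energy with a step potential.

\subsection{The model}
We consider critical points $u:\R^n\to[-1,1]$ of
\[
\int\big\{|\nabla u|^2+\mathbf 1_{(-1,1)}(u)\big\}\,dx .
\]
This is the endpoint $\alpha=0$ of the family of potentials $(1-u^2)^\alpha$ studied by Caffarelli and C\'ordoba \cite{CC}. As in \cite{CFFS}, a continuous function $u$ is a \emph{classical solution} if $\Omega:=\{|u|<1\}$ is locally a smooth domain and
\begin{equation}\label{eq:AC}
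\Delta u=0\quad\text{in }\Omega,\qquad |\nabla u|=1\quad\text{on }\partial\Omega .
\end{equation}
Let $\bn$ be the outer normal of $\Omega$ and $H:=\partial_\bn|\nabla u|$. The solution is \emph{stable} if the second variation is nonnegative, that is (see \cite[Lemma 1]{CJK}),
\begin{equation}\label{eq:stab0}
\int_{\partial\Omega}H\varphi^2\,d\cH^{n-1}\le\int_\Omega|\nabla\varphi|^2\,dx\qquad\text{for all }\varphi\in C^{0,1}_c(\overline\Omega).
\end{equation}

\subsection{De Giorgi's conjecture and its stable version}
De Giorgi \cite{DeG} conjectured that bounded monotone solutions of $\Delta u=u^3-u$ in $\R^n$ are one-dimensional for $n\le8$. The stable version asks the same of stable solutions for $n\le7$. The monotone conjecture was proved for $n=2,3$ in \cite{GG,AC}, and for $n\le 8$ under an assumption on the limits at infinity in \cite{Sav}. It fails for $n\ge9$ \cite{DKW}. In 2026 the stable version was proved in $\R^3$ in \cite{CFFFS,LLW}, and the preprint \cite{OAI} established both statements in the full range of dimensions.

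For \eqref{eq:AC}, minimizers are one-dimensional when $n\le7$ \cite{Val}. There are non-flat minimizers in $\R^8$ \cite{LWW} and non-flat monotone solutions in $\R^9$ \cite{Kam}. Chan, Fern\'andez-Real, Figalli, and Serra \cite{CFFS} classified stable solutions in $\R^3$ and monotone solutions in $\R^4$. They first classify stable solutions of the one-phase Bernoulli problem, and then apply the Gauss--Bonnet theorem to the level sets. The first step has since been extended to $n=4$ \cite{FS} and to $n=5,6$ \cite{LZ}, and it is false for $n=7$. The second step is specific to surfaces.

\subsection{Layers that do not interact}
The proof in \cite{OAI} goes through the bound $CR^{n-1}$ for the energy in $B_R$. This bound is false for stable solutions of \eqref{eq:AC}. Any family of disjoint parallel slabs of width $2$ carries a stable solution, so the energy may grow like $R^n$. A hypothetical non-flat solution could thus have unboundedly many layers. Its curved part could also be a negligible fraction of the total, and so be invisible in a blow-down normalized by the energy.

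\subsection{Contributions of the paper}
Our main result is the stable De Giorgi conjecture for \eqref{eq:AC}.

\begin{thm}\label{thm:stable}
Let $n\le7$, and let $u:\R^n\to[-1,1]$ be a classical stable solution of \eqref{eq:AC}. Then $D^2u\equiv0$ in $\{|u|<1\}$, and $u$ depends on only one Euclidean variable.
\end{thm}

The same argument gives De Giorgi's conjecture.

\begin{thm}\label{thm:mono}
Let $n\le8$, and let $u:\R^n\to[-1,1]$ be a classical solution of \eqref{eq:AC} with $\partial_nu>0$ in $\{|u|<1\}$. Then $D^2u\equiv0$ in $\{|u|<1\}$, and $u$ depends on only one Euclidean variable.
\end{thm}

\begin{remark}
\emph{(i) Sharpness.} By \cite{LWW,Kam}, neither bound on the dimension can be improved.

\noindent\emph{(ii) External results.} Besides classical tools, we use Wickramasekera's regularity theorem \cite{Wic} and the stable Bernstein theorem in $\R^7$, proved in the recent preprint \cite{HLW}. Both are stated in Appendix~\ref{app}. From \cite{CFFS} we use only Modica's inequality and Schauder estimates.

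\noindent\emph{(iii) The monotone case.} We do not deduce Theorem~\ref{thm:mono} from Theorem~\ref{thm:stable}, because the limits of $u$ as $x_8\to\pm\infty$ are not known in advance to be classical. The two theorems are proved together.
\end{remark}

\subsection{Structure of the paper}
Section~\ref{sec:overview} describes the argument. Sections~\ref{sec:prelim} and~\ref{sec:tilt} introduce a tilt function and prove the basic estimates for it. Section~\ref{sec:mult} shows that necks force high multiplicity, and Section~\ref{sec:gap} studies the distance between consecutive layers. Sections~\ref{sec:selection} and~\ref{sec:end} conclude the proof. The facts that concern only minimal hypersurfaces are in Appendix~\ref{app}.

\section{Overview of the proof}\label{sec:overview}

\subsection{The main steps}
We call \emph{necks} the points where $|\nabla u|$ is not close to $1$. If there are no necks, then $u$ is flat by the stable Bernstein theorem (Lemma~\ref{lem:decay}). So we assume that necks exist.

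\begin{enumerate}[1.]
\item \emph{An exact tilt function.} For each direction $e$ we construct a function $\sigma_e$ of $\nabla u$, comparable to $\dist(\nabla u,\{\pm e\})$, which is a strict subsolution of the linearized problem (Lemma~\ref{lem:tilt}). It plays the role of the tilt in \cite{SS}, and allows a De Giorgi iteration like Bellettini's \cite{Bel}. Projections of $\nabla u$ were used as test functions for the Bernoulli problem in \cite{FS,LZ}. The new ingredient is a polynomial correction that controls the whole Hessian.

\item \emph{Layers cannot cross.} Lemma~\ref{lem:cross} is a quantitative form of this fact. It applies to two families of layers of unrelated sizes.

\item \emph{Necks force high multiplicity.} Around a neck, the number of layers tilted with respect to any given direction tends to infinity with the scale (Proposition~\ref{prop:mult}). Otherwise we blow down and study the set where the area blows up, as in \cite{Whi}. A weighted estimate in the style of \cite{SSY} shows that the singular set has codimension larger than four. A local version of the harmonic function argument of Cao, Shen, and Zhu \cite{CSZ} then separates the curved layers from the flat ones.

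\item \emph{Close layers stay close.} The distance between disjoint minimal hypersurfaces is essentially a supersolution of the Jacobi equation (see \cite{Ilm}). We prove a version of this for the gap $d\ge1$ between consecutive layers (Proposition~\ref{prop:gap}). Its error terms involve only boundedly many layers at each scale, so by point 3 they can be absorbed. It follows that there are tilted layers with bounded gap at all large scales.

\item \emph{Conclusion.} Following Ecker and Huisken \cite{EH}, we consider a high power of the quotient of a subsolution by a supersolution, here the tilt and a power of the gap. At a suitable center and scale, this weight concentrates on whole hyperplanes tilted with respect to $e$. Two choices of $e$ contradict point 2.
\end{enumerate}

\subsection{Notation}
We write $m:=n-1$ and
\[
p:=\nabla u,\qquad v:=1-|p|^2,\qquad \varrho:=1+|p|^2,\qquad V:=2\varrho|D^2u|^2 .
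\]
Unless stated otherwise, integrals are over (subsets of) $\Omega$ with respect to Lebesgue measure, and sets such as $\{\sigma_e>k\}$ are subsets of $\Omega$. Test functions belong to $C_c^{0,1}(\overline\Omega)$ and need not vanish on $\partial\Omega$. We denote by $B_s(E)$ the $s$-neighborhood of a set $E$. An \emph{$s$-net} of $E$ is a maximal $s$-separated subset. The constants $C,c>0$ may depend on the parameters fixed up to that point.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic identities}
Modica's inequality gives $0\le v\le1$ (see \cite[Section 10.1]{CFFS}). In $\Omega$ we have $\Delta\varrho=-\Delta v=2|D^2u|^2$, and on $\partial\Omega$
\begin{equation}\label{eq:bdry}
\bn=up,\qquad D^2u\,\bn=Hp,\qquad \Div_{\partial\Omega}\bn=-H\le0 .
\end{equation}
If a directional derivative $h$ of $u$ is positive in $\Omega$, then $\partial_\bn h=Hh$ and Hopf's lemma make it positive on $\overline\Omega$. Testing $\Delta h=0$ with $\varphi^2/h$ then gives \eqref{eq:stab0}. Thus monotone solutions are stable. Since stability is preserved by adding variables, we assume from now on:
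\begin{equation}\tag{H}\label{H}
\text{$u$ is nonconstant and stable, and either $n=7$, or $n=8$ and $p\cdot e_*>0$ in $\Omega$ for a unit vector $e_*$.}
\end{equation}

Replacing $\varphi$ by $\varrho\varphi$ in \eqref{eq:stab0}, and using $\partial_\bn\varrho=H\varrho$, we obtain
\begin{equation}\label{eq:stab}
\int V\varphi^2\le\int\varrho^2|\nabla\varphi|^2 .
\end{equation}
In particular $\int_{B_r(x)}V\le Cr^{n-2}$. The tensor $(\varrho I-2p\otimes p)\mathbf 1_\Omega$ is divergence free and has trace at least $m\varrho\mathbf 1_\Omega$, so
\begin{equation}\label{eq:mono}
r\mapsto r^{-m}\int_{B_r(x)}\varrho\quad\text{is nondecreasing.}
\end{equation}
Finally, the fields $p_ie_j-p_je_i$ are divergence free and tangent to $\partial\Omega$. Hence
\begin{equation}\label{eq:rot}
\int(p_i\partial_j\varphi-p_j\partial_i\varphi)=0\qquad\text{for every test function }\varphi .
\end{equation}

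\subsection{The tilt function}
For $e\in\bS^m$ let $t:=p\cdot e$ and $g:=|p-te|$. With a small dimensional constant $\eps_\circ>0$, define
\[
\Psi:=v+2g^2+\tfrac23g^2t^2-\tfrac1{12}v^2,\qquad \sigma_e:=\frac{g+\eps_\circ\Psi}{\varrho}.
\]
On $\{|p|\le1\}$, $\sigma_e$ is an even Lipschitz function of $p$, comparable to $g+v$ and hence to $\dist(p,\{\pm e\})$. We also set $\sigma_0:=|p|/\varrho$.

\begin{lem}[Strict subsolution]\label{lem:tilt}
There is $c_0\in(0,1)$ such that, for $\sigma=\sigma_e$ or $\sigma=\sigma_0$ and every test function $\psi\ge0$,
\begin{equation}\label{eq:sub}
\int\varrho^2\nabla\sigma\cdot\nabla\psi\le\int V(\sigma-c_0)\psi .
\end{equation}
\end{lem}

\begin{proof}
The function $\Psi$ is a polynomial in $p$. Writing $v=1-g^2-t^2$, one computes
\[
\Psi_{gg}+\Psi_{tt}=\tfrac23,\qquad\text{and}\qquad p\cdot\nabla_p\Psi-\Psi=-2t^4\quad\text{on }\{|p|=1\}.
\]
At a given point, let $P$ be the projection onto a $2$-plane containing $e$ and $p$, and let $b:=|(I-P)D^2u|$. Since $D^2u$ is trace free, it differs by $O(b)$ from a trace-free symmetric matrix supported on that plane. The square of such a matrix is a multiple of $P$. Therefore
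\[
\Delta(\Psi(p))=D_p^2\Psi:(D^2u)^2=\tfrac13|D^2u|^2+O(b|D^2u|).
\]
For $s\in(0,1)$, the function $g_s:=\sqrt{g^2+s^2}$ satisfies $D_p^2g_s\ge\frac12(I-P)$ and $p\cdot\nabla_pg_s\le g_s$. So, for $\eps_\circ$ small, $F:=g_s+\eps_\circ\Psi$ satisfies
\[
\Delta F\ge\tfrac12b^2+\tfrac{\eps_\circ}3|D^2u|^2-C\eps_\circ b|D^2u|\ge2c_0|D^2u|^2\quad\text{in }\Omega,\qquad \partial_\bn F\le HF\quad\text{on }\partial\Omega,
\]
where we used \eqref{eq:bdry}. The same two inequalities hold for $F=\sqrt{|p|^2+s^2}$, because $|D^2u\,p|^2\le\frac{n-1}n|D^2u|^2|p|^2$. In both cases $\partial_\bn(F/\varrho)\le0$ and
\[
\Div\big(\varrho^2\nabla(F/\varrho)\big)=\varrho\Delta F-F\Delta\varrho\ge V(c_0-F/\varrho).
\]
Integrate against $\psi$ and let $s\to0$.
\end{proof}

Let $0<k\le c_0/2$ and $f:=(\sigma-k)_+$. Taking $\psi=f\eta^2$ in \eqref{eq:sub} gives
\[
\int\varrho^2|\nabla(f\eta)|^2+\frac{c_0}2\int Vf\eta^2\le\int Vf^2\eta^2+\int\varrho^2f^2|\nabla\eta|^2 .
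\]
By \eqref{eq:stab} this bounds $\int Vf\eta^2$. Since $f$ is bounded, it then bounds the first term as well:
\begin{equation}\label{eq:cacc}
\int\big(Vf\eta^2+|\nabla f|^2\eta^2\big)\le C\int f^2|\nabla\eta|^2 .
\end{equation}

\begin{lem}\label{lem:sea}
We have $\sup_x r^{-n}\int_{B_r(x)}v\to0$ as $r\to\infty$.
\end{lem}

\begin{proof}
The function $w:=1-v\mathbf 1_\Omega$ is locally Lipschitz in $\R^n$, and $\int_{B_r}|\nabla w|^2\le Cr^{n-2}$. The identity $\int v|p|^2\eta=-\int u\,p\cdot\nabla(v\eta)$ gives $\int_{B_r}w(1-w)\le Cr^{n-1}$. So every blow-down of $w$, with arbitrary centers, is an $H^1_{\rm loc}$ function with values in $\{0,1\}$, hence a constant. Thus for large $r$ the average of $w$ over $B_r(x)$ is close to $0$ or to $1$. By continuity, the same alternative holds for all $x$.

Suppose the averages are close to $0$. By Liouville's theorem there is $x\in\partial\Omega$. Extend $\sigma_0$ continuously by $\frac12$ outside $\Omega$. Its $L^2$ average over $B_r(x)$ is small, so De Giorgi's iteration in $\R^n$, based on \eqref{eq:cacc}, gives $\sigma_0(x)\le c_0/2$. This contradicts $\sigma_0(x)=\frac12$.
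\end{proof}

\subsection{Necks and sheets}

\begin{defn}\label{def:adm}
A connected minimal hypersurface $M$ in $\R^n$, with second fundamental form $A$, is \emph{admissible} if $\int_M|A|^2\varphi^2\le\int_M|\nabla\varphi|^2$ for all $\varphi\in C_c^1(M)$ and, when $n=8$, either $e_*$ is everywhere tangent to $M$, or $M$ is a smooth graph over an open subset of $e_*^\perp$.
\end{defn}

By the strong maximum principle for $\nu\cdot e_*$, where $\nu$ is the unit normal, the last alternative holds for every connected minimal hypersurface that is a $C^2$ limit of graphs over $e_*^\perp$. In particular, admissibility passes to smooth limits.

\begin{lem}[Hessian decay]\label{lem:decay}
There is $\delta_\circ\in(0,\frac12)$ such that the \emph{neck set} $\cX:=\{v\ge\delta_\circ\}$ satisfies
\[
|D^2u(x)|^2+v(x)\le C\dist(x,\cX)^{-2}\qquad\text{whenever }x\in\Omega\text{ and }\dist(x,\cX)\ge C .
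\]
\end{lem}

\begin{proof}
Suppose first that $v\le\frac12$ and $|D^2u|\le C/R$ in a ball of large radius $R$. By Schauder estimates at unit scale (see \cite[Section 3.3]{CFFS}), the higher derivatives of $u$ are also $O(1/R)$. We have $\Delta(1-u^2)\le-1$, and $(2-u^2)\cosh(cx_i)$ is superharmonic for small $c$. These barriers give $v\le CR^{-2}$ in a smaller ball, and then $|\nabla v|+|D^2v|\le CR^{-2}$. The mean curvature of the level sets is $p\cdot\nabla v/(2|p|^3)$. After rescaling by $1/R$, it is $O(1/R)$ and uniformly Lipschitz. So the rescaled level sets subconverge in $C^2$ to minimal hypersurfaces as $R\to\infty$. These are admissible, as we see by testing \eqref{eq:stab} with functions that are constant along the gradient lines of $u$.

It remains to prove the Hessian bound. If it fails for every choice of the constants, point picking gives $x_j\in\overline\Omega$ with $\kappa_j:=|D^2u(x_j)|>0$ such that $|D^2u|\le2\kappa_j$ and $v\le1/j$ in $B_{j/\kappa_j}(x_j)$. If $\kappa_j\ge c$, the functions $\kappa_j(u(x_j+\cdot/\kappa_j)-u(x_j))$ subconverge smoothly near the origin, up to the boundary. The limit is harmonic, with gradient of length one and nonzero Hessian, which is impossible. If $\kappa_j\to0$, the level sets through $x_j$, rescaled by $\kappa_j$, subconverge to a complete two-sided admissible hypersurface. It is not flat, since $|D^2u\,p|=O(\kappa_j^2)$. This contradicts Lemma~\ref{lem:bern}(a).
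\end{proof}

If $\cX=\varnothing$, then $D^2u\equiv0$ and $|p|\equiv1$ in $\Omega$. The components of $\Omega$ are then disjoint slabs, hence parallel, and both theorems follow. \emph{From now on we assume $\cX\neq\varnothing$ and seek a contradiction.}

Let $R=\dist(x,\cX)$ be large. In $B_{cR}(x)$, the set $\Omega$ is a disjoint union of \emph{sheets}. Each has thickness $2+O(R^{-2})$ and lies between two graphs of curvature $O(1/R)$, on which $u=-1$ and $u=1$. Since the sheets are disjoint, two of them at distance $s$ have normals that agree, up to sign, within $C\sqrt{(1+s)/R}$.

\section{Tilt estimates}\label{sec:tilt}

\subsection{A density estimate}
Fix $k_0\in(0,c_0/8)$ such that $\sigma_e\ge3k_0$ on $\cX$ for all $e\in\bS^m$.

\begin{lem}\label{lem:dens}
For all $x\in\cX$, $e\in\bS^m$, and $r\ge1$, we have $|\{\sigma_e>k_0\}\cap B_r(x)|\ge cr^m$.
\end{lem}

\begin{proof}
\noindent\textbf{Step 1:} Let $a$ be a test function with values in $[0,1]$, and let $P:=\int(|\nabla a|+a|D^2u|)$. We claim that
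\begin{equation}\label{eq:sob}
|\{a=1\}|\le C\Big(P+\int a\Big)^{\frac n{n-1}}\qquad\text{and}\qquad |\{a=1\}|\le C\big(P+P^{\frac m{m-1}}\big).
\end{equation}
The first bound follows from the Sobolev inequality for $a\mathbf 1_\Omega$, since $\int_{\partial\Omega}a=\int\Div(aup)\le P+\int a$.

For the second, we multiply $a$ by cut-off functions of $p$ and reduce to two cases. If $a$ is supported in $\{|p|\le\frac12\}$, it vanishes on $\partial\Omega$ and $|\{a=1\}|\le CP^{n/(n-1)}$. Otherwise, after a rotation, $a$ is supported in $\{p_1\ge c\}$. By \eqref{eq:rot}, the function $Q:=\int ap_1\,dx_1$ on $\R^m$ has total variation at most $CP$, so $\int Q^{m/(m-1)}\le CP^{m/(m-1)}$. Given a point where $a=1$, let $I$ be the maximal segment through it that is parallel to $e_1$ and contained in $\{a>\frac12\}$. Its length is at most $2/c$. If both ends of $I$ lie on $\partial\Omega$, then $u$ runs from $-1$ to $1$ along $I$, and $Q\ge1$ on that line. Such points have measure at most $C\int_{\{Q\ge1\}}Q$. At the other points $\int_I|\nabla a|\ge\frac12$, so they have measure at most $CP$.

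\medskip\noindent\textbf{Step 2:} Let $W_j$ be the measure of $\{\sigma_e>k_0(2-2^{-j})\}\cap B_{(1+2^{-j})r/2}(x)$, and let $y_j:=r^{-m}W_j$. Apply \eqref{eq:sob} to the product of a spatial cut-off and a cut-off in $\sigma_e$. By \eqref{eq:cacc} and Cauchy--Schwarz, $P\le C^{j+1}W_j/r$. Hence
\[
y_{j+1}\le C^{j+1}y_j\min\Big\{W_j^{1/m},\ r^{-1}+y_j^{1/(m-1)}\Big\}.
\]
Either $r^{-1}\le y_j^{1/(2m)}$ or $W_j\le y_j^{1/2}$. So $y_{j+1}\le C^{j+1}y_j^{1+1/(2m)}$ as long as $y_j\le1$. If $y_0$ were small, then $y_j\to0$ and $\sigma_e(x)\le2k_0$, a contradiction.
\end{proof}

\subsection{Sheets cannot cross}
Let $0<\kappa\le\frac1{100}$. A \emph{$\kappa$-weight in direction $e$} is a locally Lipschitz function $a\ge0$ on $\overline\Omega$ supported in $\{|p-e|\le\kappa\}$. In coordinates where $e=e_n$, the function $\mathsf F(x',h):=\int_{-h}^hap_n\,dx_n$ counts the sheets above $x'$. By \eqref{eq:rot},
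\[
\partial_j\mathsf F=\big[ap_j\big]_{x_n=-h}^{x_n=h}+\int_{-h}^h(p_n\partial_ja-p_j\partial_na)\,dx_n\qquad(j<n)
\]
in the sense of distributions, with all integrands extended by zero outside $\Omega$. Therefore
\begin{equation}\label{eq:sweep}
|\nabla_{x'}\mathsf F|\le2\kappa\,\partial_h\mathsf F+C\int_{-h}^h|\nabla a|\,dx_n .
\end{equation}
We say that $a$ is \emph{spread} in $B_r(y)$ if
\[
\int_{B_{L_\kappa r}(y)}(r|\nabla a|-a)_+<\eps_\kappa\int_{B_r(y)}a ,
\]
where $L_\kappa$ and $\eps_\kappa$ are given by the next lemma. Note that
\begin{equation}\label{eq:young}
(r|\nabla a|-a)_+\le r^2|\nabla\sqrt a|^2 .
\end{equation}

\begin{lem}[No crossing]\label{lem:cross}
There are $L_\kappa,\eps_\kappa>0$ such that two $\kappa$-weights in directions $e$ and $e'$, with $|e\pm e'|\ge20\kappa$, are never spread in the same ball.
\end{lem}

\begin{proof}
The argument is scale invariant, so let the ball be $B_1$. Put $L=L_\kappa:=C/\kappa$ and $W:=\operatorname{span}(e,e')$. Let $a$ be a spread weight in direction $e$, and choose coordinates with $e=e_n$ and $W=\operatorname{span}(e_1,e_n)$. Normalize $\int_{B_1}a=1$ and set $\varpi:=(|\nabla a|-a)_+$.

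Insert $|\nabla a|\le a+\varpi$ in \eqref{eq:sweep} and apply Gr\"onwall's inequality along segments. For a.e.\ $x',y'$ in the unit ball $B_1'\subset\R^m$,
\[
\mathsf F(y',2)\ge c\,\mathsf F(x',1)-C\int_0^1\!\!\int_{-2}^2\varpi\big((1-s)x'+sy',x_n\big)\,dx_n\,ds .
\]
Averaging in $x'$ gives $\int_{B_1'}(c-\mathsf F(\cdot,2))_+\le C\eps_\kappa$. So, for more than half of the points $w\in W^\perp\cap B_{1/2}$, we have $\int_{(w+W)\cap B_L}\varpi\le C\eps_\kappa$, and $\mathsf F(w+se_1,2)\ge c/2$ for some $|s|<\frac12$.

In the plane $w+W$, the level curves of $u$ inside $\{a>0\}$ are graphs over the $x_1$-axis with slope at most $2\kappa$. Consider those that meet the segment $\{x_1=s,\ |x_n|<2\}$; each meets it once. If such a curve does not extend over all of $\{|x_1|\le L/2\}$, then $a$ vanishes at one of its ends. In that case the value of $a$ on the segment is at most $e^{2L}$ times the integral of $\varpi$ along the curve. If this happened for all these curves, the coarea formula would give $c/2\le Ce^{2L}\eps_\kappa$, which is false for $\eps_\kappa$ small. So one of the curves extends over $\{|x_1|\le L/2\}$.

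If both weights were spread, some plane $w+W$ would contain such a curve for each of them. The two curves pass within distance $3$ of $w$, and their directions differ by at least $15\kappa$. Hence they intersect. At the intersection $p$ is within $\kappa$ of both $e$ and $e'$, which is impossible.
\end{proof}

\begin{lem}[Poincar\'e inequality]\label{lem:poinc}
There is a dimensional constant $C_1$ with the following property. For every small $k>0$ there is $C_k$ such that, for all $e\in\bS^m$, $y\in\R^n$, and $r\ge C_k$,
\[
\min_{e'\in\bS^m}|\{\sigma_{e'}>C_1k\}\cap B_r(y)|\le C_kr^2\int_{\{\sigma_e>k\}\cap B_{C_kr}(y)}V .
\]
\end{lem}

\begin{proof}
Let $\kappa$ be a large multiple of $k$. Choose finitely many smooth functions $\psi_i$ of $p$, locally constant on $\{\sigma_e\le k\}$, with $\sum\psi_i^2\ge1$ on $\{|p|\le1\}$. We require that $\psi_0$ vanish on $\{v\le c\kappa\}$ and that the other $\psi_i^2$ be $\kappa$-weights. By Lemma~\ref{lem:sea}, $\psi_0(p)\mathbf 1_\Omega$ vanishes on half of $B_r(y)$, so the usual Poincar\'e inequality bounds $\int_{B_r(y)}\psi_0^2$ by the right-hand side. By \eqref{eq:young}, the same bound holds for each $\psi_i^2$ that is not spread. By Lemma~\ref{lem:cross}, the spread ones are all supported within distance $21\kappa$ of a single pair $\pm e'$.
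\end{proof}

\section{Necks force high multiplicity}\label{sec:mult}

The goal of this section is the following improvement of Lemma~\ref{lem:dens}.

\begin{prop}\label{prop:mult}
There is $k_1>0$ such that
\[
\lim_{r\to\infty}\ \inf_{x\in\cX,\ e\in\bS^m}r^{-m}|\{\sigma_e>k_1\}\cap B_r(x)|=\infty .
\]
\end{prop}

Together with Lemma~\ref{lem:poinc}, it gives the statement that we will use.

\begin{cor}\label{cor:mult}
There are $k\in(0,k_0/2)$ and a nondecreasing function $\Lambda\ge0$, with $\Lambda(r)\to\infty$ as $r\to\infty$, such that
\[
\int_{\{\sigma_e>2k\}\cap B_r(x)}V\ge\Lambda(r)\,r^{m-2}\qquad\text{for all }x\in\cX,\ e\in\bS^m,\ r>0 .
\]
\end{cor}

\begin{proof}[Proof of Proposition~\ref{prop:mult}]
The constant $k_1\ll k_0$ is chosen in Step 3. Suppose the statement fails. After passing to a subsequence and rotating, there are $x_j\in\cX$ and $r_j\to\infty$ such that $\sigma:=\sigma_{e_n}$ satisfies
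\begin{equation}\label{eq:bdd}
|\{\sigma>2k_1\}\cap B_{r_j}(x_j)|\le Cr_j^m,\qquad \int_{\{\sigma>3k_1\}\cap B_{3r_j/4}(x_j)}V\le Cr_j^{m-2}.
\end{equation}
The second bound follows from the first by \eqref{eq:cacc}. We rescale $B_{r_j}(x_j)$ to $B_1$, and let $\mu_j$ be the image of $r_j^{-m}\mathbf 1_\Omega\,dx$. Along a subsequence:
\begin{itemize}
\item The rescaled neck sets converge to a closed set $S\ni0$.
\item There is a relatively closed set $Z\subset B_1$ such that $\mu_j\to\infty$ on every open set that meets $Z$, and $\mu_j$ converges to a Radon measure $\mu$ on $B_1\setminus Z$.
\item By Lemma~\ref{lem:decay}, the sheets converge to a minimal lamination of $B_1\setminus S$.
\end{itemize}
The set $Z\setminus S$ consists of the leaves near which the number of sheets is unbounded. By \eqref{eq:bdd}, $\sigma(\nu)\le2k_1$ on these leaves. The remaining leaves form a properly embedded hypersurface $\Sigma$ of $B_1\setminus(Z\cup S)$. Its components are admissible, and on each of them $\mu$ is an even integer multiple of $\cH^m$.

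By Lemmas~\ref{lem:dens} and~\ref{lem:poinc}, a large ball of radius $r$ centered on $\cX$ contributes at least $cr^{m-2}$ to the second integral in \eqref{eq:bdd}. Hence $\cH^{m-2}(S\cap B_{1/2})<\infty$.

\medskip\noindent\textbf{Step 1:} We show that $S\cap B_{1/2}\subset Z$.

Let $y\in S\cap B_{1/2}\setminus Z$. By \eqref{eq:mono}, $\mu(B_s)\le Cs^m$ for balls near $y$. So, near $y$, the set $S$ is $\mu$-null and $\mu$ is the weight of a stationary integral varifold. This varifold is smooth by Lemma~\ref{lem:bern}(b). Let $e'$ be its normal at $y$, or any direction if $y$ is not in its support. For small $s$, the $\mu_j$-measure of $\{\sigma_{e'}>k_0\}\cap B_s(y)$ tends to zero. This contradicts Lemma~\ref{lem:dens}.

\medskip\noindent\textbf{Step 2:} We describe $Z$ and the tilted sheets near it.

Let $\kappa:=Ck_1$. Let $a_\pm$ be $\kappa$-weights in directions $\pm e_n$, depending only on $p$, with $a_++a_-=1$ on $\{\sigma\le3k_1\}$. In the rescaled variables, $\int_{B_{1/2}}|\nabla a_\pm|\,d\mu_j\le C$ by \eqref{eq:bdd}. On the other hand, $\int(a_++a_-)\,d\mu_j\to\infty$ on every ball $B_s(z)$ with $z\in Z$. Integrate \eqref{eq:sweep} along segments parallel to $y'-z'$, with heights measured from $z_n$, and let $j\to\infty$ and then $s\to0$. We obtain:
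\begin{equation}\label{eq:sat}
\text{if $z\in Z\cap B_{1/8}$ and $|y'|\le\tfrac14$, then $Z$ contains a point $(y',y_n)$ with $|y_n-z_n|\le2\kappa|y'-z'|$.}
\end{equation}

Moreover, in any small ball centered on $Z\cap B_{1/8}$, one of $a_\pm$ is spread for large $j$. By Lemma~\ref{lem:cross}, a $\kappa$-weight $a=\psi(p)^2$ whose direction is $20\kappa$ away from $\pm e_n$ is not spread there. We sum the resulting inequalities over $s$-nets of $Z\cap B_{1/8}$ and over finitely many dyadic $s$, using \eqref{eq:bdd} and
\[
\sum_{s\text{ dyadic}}s^{-2}(2s|\nabla a|-a)_+\le C|\nabla\sqrt a|^2 .
\]
The set $\{v\ge c\kappa\}$, which these weights do not cover, has $\mu_j$-measure $O(r_j^{-2})$ in $B_{1/2}$. This follows from \eqref{eq:bdd}, Lemma~\ref{lem:sea}, and the Poincar\'e inequality at a fixed scale. Let $\tau$ be a limit of the restrictions of $\mu_j$ to $\{\dist(p,\{\pm e_n\})\ge30\kappa\}$. We conclude that
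\begin{equation}\label{eq:hardy}
\sum_{s\le1\text{ dyadic}}s^{-2}\,\tau\big(B_s(Z)\cap B_{1/10}\big)<\infty .
\end{equation}
In particular $\tau(Z\cap B_{1/10})=0$, and Lemma~\ref{lem:dens} gives, for small $s$,
\begin{equation}\label{eq:low}
\mu\big(\Sigma\cap\{\sigma(\nu)\ge k_0\}\cap B_s(y)\big)\ge cs^m\qquad\text{for all }y\in S\cap B_{1/20}.
\end{equation}

\medskip\noindent\textbf{Step 3:} We show that
\begin{equation}\label{eq:codim}
S\cap B_{1/50}\text{ can be covered by }Cs^{4.04-m}\text{ balls of radius }s .
\end{equation}

On $\Sigma$, let $g:=|\nabla x_n|=\sqrt{1-\nu_n^2}$ and $\omega:=\nabla x_n/g$. The Jacobi equation for $\nu_n$ gives $g\Delta g=\nu_n^2|A|^2-|A\omega|^2$, and $|\nabla g|=|\nu_n||A\omega|$. Since $|A\omega|^2\le\frac{m-1}m|A|^2$, for $\beta:=0.85$ we get
\[
\Delta g^\beta\ge\beta g^{\beta-2}|A\omega|^2\Big[\Big(\beta-\frac{m-2}{m-1}\Big)\nu_n^2-g^2\Big].
\]
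As $m\le7$, the right-hand side is nonnegative where $g\le\frac1{10}$, and it is always at least $-0.73|A|^2g^\beta$. So we can fix a small dimensional $k_2>0$ such that $\Phi:=(g^\beta-k_2)_+$ satisfies
\begin{equation}\label{eq:Phi}
\Delta\Phi\ge-0.74|A|^2\Phi\quad\text{weakly},\qquad \Phi\ge c\quad\text{on }\{\sigma(\nu)\ge k_0\}.
\end{equation}
We take $k_1\ll k_2^{1/\beta}$. Then $\mu\le\tau$ on $\{\Phi>0\}$.

Let $t(x):=\inf\{s\ge0:x-se_n\in Z\}$. By \eqref{eq:sat}, $t$ is locally Lipschitz on $B_{1/20}\cap\{0<t<\frac1{20}\}$, with Euclidean gradient within $2\kappa$ of $e_n$. Let $\eta$ be Lipschitz with compact support in this set. For $q:=1.02$ and $\eps>0$ define
\[
\varphi:=\Phi^{q+1}(t+\eps)^{-q}\eta,\qquad\xi:=\frac{\nabla\Phi}\Phi,\qquad\zeta:=\frac{\nabla x_n}{t+\eps},\qquad\chi:=(q+1)\xi-q\zeta,\qquad\langle f\rangle:=\int f\varphi^2\,d\mu .
\]
We test the stability inequality with $\varphi$, \eqref{eq:Phi} with $\varphi^2/\Phi$, and $\Delta x_n=0$ with $\varphi^2/(t+\eps)$. This gives
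\[
\langle|A|^2\rangle\le\langle|\chi|^2\rangle+E,\qquad \langle Q_1\rangle\le0.74\langle|A|^2\rangle+E,\qquad|\langle Q_2\rangle|\le E,
\]
where
\[
Q_1:=(2q+1)|\xi|^2-2q\,\xi\cdot\zeta,\qquad Q_2:=|\zeta|^2-2\chi\cdot\zeta,\qquad E:=\theta\langle|\xi|^2+|\zeta|^2\rangle+C_\theta\int\Phi^{2q+2}(t+\eps)^{-2q}|\nabla\eta|^2d\mu .
\]
Here $\theta>0$ can be made as small as we wish by taking $k_1$ small. Now
\[
|\chi|^2=\frac{(q+1)^2}{2q+1}Q_1+\frac{q^2}{2q+1}Q_2\qquad\text{and}\qquad0.74\,\frac{(q+1)^2}{2q+1}<1 .
\]
Hence $\langle|\chi|^2\rangle\le CE$, and the bound on $\langle Q_2\rangle$ gives $\langle|\xi|^2+|\zeta|^2\rangle\le CE$, with $C$ numerical. We fix $\theta$, and with it $k_1$, so as to absorb the first term of $E$. Since $g\ge c$ on $\{\Phi>0\}$,
\[
\int\Phi^{2q+2}(t+\eps)^{-2q-2}\eta^2\,d\mu\le C\int\Phi^{2q+2}(t+\eps)^{-2q}|\nabla\eta|^2\,d\mu .
\]
By \eqref{eq:hardy}, a cut-off in $\dist(\cdot,Z)$ at scale $s$ costs $o(1)$ as $s\to0$, so $\eta$ need not vanish near $Z$. Take $\eta=\eta_0^{q+1}\eta_1(t)$, where $\eta_0$ is a cut-off between $B_{1/40}$ and $B_{1/20}$, and $\eta_1=1$ near $t=0$. Young's inequality and the limit $\eps\to0$ give
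\[
\int_{B_{1/40}}\Phi^{2q+2}\,t^{-4.04}\,d\mu<\infty .
\]
The same holds for the upward distance $t'$ to $Z$. If $y\in S\cap B_{1/50}$, then $\min\{t,t'\}\le2s$ in $B_s(y)$ by Step 1 and \eqref{eq:sat}. So \eqref{eq:codim} follows from \eqref{eq:low}.

\medskip\noindent\textbf{Step 4:} Let $r_0:=\frac1{500}$. We show that every component $M$ of $\Sigma\cap B_{r_0/2}$ is closed in $B_{r_0/2}\setminus S$.

Otherwise, infinitely many local graphs contained in $M$ converge to a leaf in $Z$, near some point $z\notin S$. Let $S'\subset\R^m$ be the projection of $S\cap\overline B_{4r_0}$. Moving $z$ slightly along its leaf, we may assume $z'\notin S'$. Let $Y$ be the set of $x'$ with $|x'|\le2r_0$ such that the segment $[z',x']$ meets $S'$. By \eqref{eq:codim}, the compact set $Y$ has dimension less than $m-3$. So there are Lipschitz functions $\zeta:\R^m\to[0,1]$, vanishing near $Y$ and equal to $1$ on a fixed neighborhood of $z'$, with $\int|\nabla\zeta|^2+|\{\zeta<1\}|$ arbitrarily small.

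The leaf through $z$ has slope at most $2\kappa$. By continuation along segments from $z'$, it contains a graph over $\{|x'|\le2r_0\}\setminus Y$. The local graphs of $M$ that are close enough to it therefore extend to graphs in $\Sigma$ over any given compact subset of this set that is star-shaped about $z'$. Let $\phi:=\zeta(x')$ on one such graph, and $\phi:=0$ on the rest of $\Sigma\cap B_{r_0}$. Then $\phi=1$ on one disc of $M$ and $\phi=0$ on another, and both discs have size independent of $\zeta$. This contradicts Lemma~\ref{lem:sep}.

\medskip\noindent\textbf{Step 5:} We conclude the proof.

By Step 4, \eqref{eq:codim}, and Lemmas~\ref{lem:area} and~\ref{lem:bern}(b), the closure $\overline M$ of each component is a smooth properly embedded hypersurface of $B_{r_0/2}$. It is two-sided and admissible. By Lemma~\ref{lem:bern}(a), its curvature in $B_{r_0/4}$ is bounded independently of $M$.

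By \eqref{eq:low}, there are points $y\in\Sigma$ arbitrarily close to $0$ with $g(y)\ge c$. Around such a point, $\overline M$ contains a disc of fixed radius on which $g\ge c/2$. At every point of the disc close to $y$, one of $t,t'$ is at most $C|y|$. It decreases at a definite rate along the flow of $-\nabla x_n$ or $\nabla x_n$, respectively. Hence all the flow lines through a neighborhood of $y$ meet $Z$ within the disc. But $\overline M\cap Z\subset S$, which has dimension less than $m-1$. This is a contradiction.
\end{proof}

\section{The gap function}\label{sec:gap}

\subsection{Definition and error terms}
From now on $k$ is the constant of Corollary~\ref{cor:mult}. Fix a finite set $\cN\subset\bS^m$ such that every $\nu\in\bS^m$ satisfies $\sigma_e(\nu)<k$ for some $e\in\cN$, and put
\[
D:=4n(\#\cN+1),\qquad N_0:=2D+n+1 .
\]
Let $\cX_t$ be a $t$-net of $\cX$, and let $N$ be the counting measure of $\cX_1$.

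Let $L$ be a large constant and $\rho:=\max\{\dist(\cdot,\cX),L\}$. If $\dist(x,\cX)>L$, let $\delta(x)$ be the distance from $x$ to the next sheet in $B_{c\rho(x)}(x)$, on the side to which $p(x)$ points. If there is no such sheet, or if $\dist(x,\cX)\le L$, set $\delta(x):=\infty$. Define
\[
d:=\min\{\delta+u,\ \rho/L\},\qquad\lambda:=-\log d,\qquad\vartheta:=d/\rho,\qquad d\fe:=\vartheta^{N_0}(d^{-2}+V)\,dx .
\]
Since $\delta\ge1-u$, we have $d\ge1$ and $1/\rho\le\vartheta\le1/L$. The function $d$ is locally Lipschitz on $\overline\Omega$. On the set $\{\vartheta<1/L\}$ we have $d=\delta+u$, the function $\delta$ is smooth, and
\begin{equation}\label{eq:small}
|\nabla d|=|\nabla\delta+p|\le C\sqrt\vartheta,\qquad|D^2u|+|D^2\delta|+\sqrt v\le C/\rho\le C\vartheta ,
\end{equation}
with $C$ independent of $L$.

\begin{lem}\label{lem:err}
Let $\eta(x):=(1+|x-x_0|/r)^{-D}$ and $1\le t\le r$. Then
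\begin{equation}\label{eq:err1}
\int_{\{t\le d<2t\}}\eta^2\,d\fe\le Ct^{m-2}\sum_{y\in\cX_t}\eta(y)^2 .
\end{equation}
Moreover, $\fe(\{d\le T\}\cap B_r(x_0))\le C_TN(B_{2r}(x_0))$ for all $x_0\in\cX_1$ and $T\ge1$.
\end{lem}

\begin{proof}
We claim that the integral of $d^{-2}+V$ over $\{t\le d<2t\}\cap B_t(z)$ is at most $Ct^{m-2}$, for every $z$. For $t\le10$ this follows from \eqref{eq:stab}. For larger $t$, the set is at distance at least $Lt$ from $\cX$, so $V\le Ct^{-2}$ on it. The sheets that meet it are almost parallel, and each is followed by an empty layer of width $t/2$. So there are boundedly many of them, which proves the claim.

Now let $z$ range over a $t$-net of $\R^n$, and let $y$ be the point of $\cX_t$ closest to $z$. On the set above, $\vartheta\le C(1+|z-y|/t)^{-1}$ and $\eta^2\le C\eta(y)^2(1+|z-y|/t)^{2D}$. Summing over $z$ gives \eqref{eq:err1}. For the last statement, note that $\vartheta^{N_0}\le C_T\sum_{y\in\cX_1\cap B_{2r}(x_0)}(1+|x-y|)^{-N_0}$ on $\{d\le T\}\cap B_r(x_0)$.
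\end{proof}

\subsection{The gap is almost a supersolution}

\begin{prop}\label{prop:gap}
Given $\eps\in(0,1)$, if $L$ is large enough, then every test function $\varphi$ satisfies
\begin{equation}\label{eq:gap}
\int\varrho^2\nabla\lambda\cdot\nabla\varphi^2+(1-\eps)\int\big(\varrho^2|\nabla\lambda|^2+V\big)\varphi^2\le C\int\sqrt\vartheta\,|\nabla\varphi|^2+C\int\varphi^2\,d\fe .
\end{equation}
\end{prop}

\begin{proof}
Let $\zeta$ be a function of $\vartheta$, equal to $1$ for $\vartheta\le\frac1{3L}$ and to $0$ for $\vartheta\ge\frac1{2L}$. Since $|\nabla\lambda|+|\nabla\zeta|\le C/d$, replacing $\varphi$ by $\zeta\varphi$ produces only terms bounded by the right-hand side. So we may assume that $\varphi$ is supported in $\{\vartheta<1/L\}$. Let $\psi:=\varphi^2$, and denote by $\Err$ any quantity bounded by
\[
C\int\sqrt\vartheta\,\Big[\big(|\nabla\lambda|^2+|D^2u|^2+|D^2\delta|^2\big)\psi+|\nabla\varphi|^2\Big],
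\]
with $C$ depending on $\eps$ but not on $L$. We use \eqref{eq:small} throughout.

\medskip\noindent\textbf{Step 1:} Let $l_i$ be the eigenvalues of $D^2\delta$ on $\nabla\delta^\perp$. The principal curvatures of the boundary of the next sheet are $l_i/(1-\delta l_i)$, and their sum is nonpositive by \eqref{eq:bdry}. Hence $\Delta d=\Delta\delta\le-\delta(1-C\vartheta)|D^2\delta|^2$, and
\[
\Delta\lambda\ge|\nabla\lambda|^2+\Big(1-\frac ud-C\vartheta\Big)|D^2\delta|^2 .
\]
On $\partial\Omega$ we have $p\cdot\nabla d=\frac12|\nabla d|^2$. In $\Omega$ we have $D^2d\,p=D^2\delta\,\nabla d-\frac12\nabla v$, because $D^2\delta\,\nabla\delta=0$. Therefore
\[
\int_{\partial\Omega}\psi\,\partial_\bn\lambda=-\int\Div\Big(\frac{\psi|\nabla d|^2}{2d}\,p\Big)\le\Err+\int|\nabla v||\nabla\lambda|\psi .
\]
Testing $-\Delta v=2|D^2u|^2$ with $v\psi$ shows that $\int|\nabla v|^2\psi=\Err$. Thus
\begin{equation}\label{eq:g1}
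\int\nabla\lambda\cdot\nabla\psi+\Big(1-\frac\eps2\Big)\int|\nabla\lambda|^2\psi+\int\Big(1-\frac ud\Big)|D^2\delta|^2\psi\le\Err .
\end{equation}

\medskip\noindent\textbf{Step 2:} The term with $u/d$ is negligible. Indeed, with $G:=\psi|D^2\delta|^2/d$,
\[
0=\int\Div\big((1-u^2)G\nabla\delta\big)=2\int uG+\Err .
\]
Here we used $p\cdot\nabla\delta=-1+O(\sqrt\vartheta)$ and $\nabla\delta\cdot\nabla|D^2\delta|^2=-2\operatorname{tr}(D^2\delta)^3$.

\medskip\noindent\textbf{Step 3:} We compare $D^2\delta$ with $D^2u$. By \eqref{eq:bdry},
\[
\int\Div(\psi D^2u\,\nabla d)=\frac12\int_{\partial\Omega}\psi H|\nabla d|^2=\frac12\int\Div\big(\psi|\nabla d|^2D^2u\,p\big)=\Err .
\]
The left-hand side equals $\int\psi\,D^2u:(D^2u+D^2\delta)+\Err$. Hence $\int|D^2u|^2\psi\le\int|D^2\delta|^2\psi+\Err$. Together with \eqref{eq:g1} and Step 2, this gives
\[
\int\nabla\lambda\cdot\nabla\psi+\Big(1-\frac\eps2\Big)\int\big(|\nabla\lambda|^2+|D^2u|^2\big)\psi+\frac\eps2\int|D^2\delta|^2\psi\le\Err .
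\]
Finally, $\varrho=2+O(\vartheta^2)$. Since $\vartheta\le1/L$, for $L$ large we can absorb all the terms of $\Err$ except the last.
\end{proof}

Fix $K\in(0,1)$ so close to $1$ that, with $\eps:=(1-K)/2$,
\begin{equation}\label{eq:K}
\big(1-K(1-\eps)\big)\sup\sigma_e\le c_0/4 ,
\end{equation}
and fix $L$ accordingly. For a large constant $\ell$ define
\[
h:=(d/\ell)^K,\qquad G_e:=\{\sigma_e-k>h\}.
\]
Thus $G_e$ consists of tilted points with $d\le C\ell$. Note that $\nabla h=-Kh\nabla\lambda$.

\subsection{Close sheets persist at large scales}

\begin{prop}\label{prop:persist}
If $\ell$ is large enough, then for all $e\in\bS^m$, $x_0\in\R^n$, and $r\ge C\ell$,
\[
r^2N(B_r(x_0))\le C\int_{G_e}\big(1+|x-x_0|/r\big)^{-2D}\,dx .
\]
\end{prop}

\begin{proof}
The constants in this proof do not depend on $\ell$. Let $\eta$ be as in Lemma~\ref{lem:err}; it decays fast enough to be used as a cut-off. Let $\Gamma$ be the convex function with $\Gamma(0)=0$ and $\Gamma'(s)=\min\{1,(s_+/k)^{3N_0}\}$. Set
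\[
s:=\sigma_e-k-h,\qquad f:=\Gamma(s),\qquad\psi:=f\,\Gamma'(s)\eta^2 .
\]
We add \eqref{eq:sub}, tested with $\psi$, to \eqref{eq:gap}, tested with $\varphi^2=Kh\psi$. Since $1-\eps-K=\eps$,
\[
\int\varrho^2\nabla s\cdot\nabla\psi+K\eps\int\varrho^2h|\nabla\lambda|^2\psi\le\int V\big(\sigma_e-c_0-K(1-\eps)h\big)\psi+C\int\sqrt\vartheta\,|\nabla\varphi|^2+C\int h\psi\,d\fe .
\]
On $G_e$ we have $h\le\sigma_e$ and $s\le f+k$. So the parenthesis is at most $f-c_0/2$, by \eqref{eq:K}. Also $\nabla s\cdot\nabla\psi\ge|\nabla(f\eta)|^2-f^2|\nabla\eta|^2$. Using \eqref{eq:stab} for $f\eta$, we get
\[
\int\big(V+h|\nabla\lambda|^2\big)\psi\le C\int_{G_e}|\nabla\eta|^2+C\int\frac{\sqrt\vartheta}{s^2}\,h\big(V+|\nabla\lambda|^2\big)\psi+C\int h\psi\,d\fe .
\]
Where $\sqrt\vartheta\le cs^2$, the middle term is absorbed by the left-hand side. Elsewhere $\psi/s^2\le C\vartheta^{N_0}\eta^2$. Moreover, $\psi\ge c\eta^2$ on $\{\sigma_e>2k\}\cap B_{c\ell}(\cX)$, because $h\le k/2$ there. Hence
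\begin{equation}\label{eq:I}
I:=\int_{\{\sigma_e>2k\}\cap B_{c\ell}(\cX)}V\eta^2\le C\int_{G_e}|\nabla\eta|^2+C\int_{G_e}h\eta^2\,d\fe .
\end{equation}

Fix $r_1\ge1$ with $\Lambda(r_1)>0$. For dyadic $t\in[1,C\ell]$ let $\hat t:=\max\{r_1,c't\}$, with $c'$ so small that $\hat t\le c\ell$. Corollary~\ref{cor:mult}, applied to the balls $B_{\hat t}(y)$ with $y\in\cX_t$, gives
\begin{equation}\label{eq:I2}
t^{m-2}\sum_{y\in\cX_t}\eta(y)^2\le CI/\Lambda(\hat t\,).
\end{equation}
By \eqref{eq:err1}, the last term in \eqref{eq:I} is at most $CI\sum_t(t/\ell)^K/\Lambda(\hat t\,)$. The sum tends to zero as $\ell\to\infty$, so this term can be absorbed. The result follows from \eqref{eq:I2} with $t=1$.
\end{proof}

We fix such an $\ell$, with $\ell^{-K}<k$.

\subsection{An almost log-subharmonic weight}
For a large integer $J$ define
\[
b_e:=\frac{\sigma_e-k}h,\qquad a_e:=\big(b_e-\tfrac12\big)_+^J,\qquad\omega_e:=|\nabla\log a_e|+|D^2u|,\qquad\cE_e(U):=\int_Ua_e\omega_e^2 .
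\]
On $\{a_e>0\}$ we have $\sigma_e>k$, $d\le C$, and $b_e\le C$. On $G_e$ we have $a_e\ge2^{-J}$. From now on, dependence on $J$ is always indicated.

\begin{lem}\label{lem:steep}
For $a=a_e$ and every test function $\eta$,
\begin{equation}\label{eq:steep}
\int\varrho^2\nabla a\cdot\nabla\eta^2+\Big(1-\frac CJ\Big)\int\varrho^2\frac{|\nabla a|^2}a\eta^2+cJ\int Va\eta^2\le\frac1J\int a|\nabla\eta|^2+C_J\int_{\{a>0\}}\vartheta^{N_0}\big((1+V)\eta^2+|\nabla\eta|^2\big).
\end{equation}
In particular, for balls centered on $\cX_1$ and $r\ge1$,
\begin{equation}\label{eq:cacc2}
\cE_e(B_r)+J\int_{B_r}Va_e\le\frac C{r^2}\int_{B_{2r}}a_e+C_JN(B_{4r}).
\end{equation}
\end{lem}

\begin{proof}
Write $b=b_e$, $\beta:=(b-\frac12)_+$, and $\psi:=J\beta^{J-1}\eta^2$. We add \eqref{eq:sub}, tested with $\psi/h$, to \eqref{eq:gap}, tested with $\varphi^2=Kb\psi$. Since $\nabla b=h^{-1}\nabla\sigma_e+Kb\nabla\lambda$, and by \eqref{eq:K}, we obtain
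\[
\int\varrho^2\nabla b\cdot\nabla\psi+\frac{c_0}2\int\frac Vh\psi\le-\int\varrho^2\big(2K\nabla b\cdot\nabla\lambda+K\eps b|\nabla\lambda|^2\big)\psi+C\int\sqrt\vartheta\,|\nabla\varphi|^2+C\int\psi\,d\fe .
\]
Here $\nabla b\cdot\nabla\psi=\nabla a\cdot\nabla\eta^2+(1-\frac1J)\eta^2|\nabla a|^2/a$. The first term on the right is at most $C\int|\nabla b|^2\psi\le\frac CJ\int\eta^2|\nabla a|^2/a$. Next,
\[
\sqrt\vartheta\,|\nabla\varphi|^2\le C\sqrt\vartheta\big(J^3\beta^{J-3}|\nabla b|^2\eta^2+J\beta^{J-1}|\nabla\eta|^2\big).
\]
Where $\sqrt\vartheta\le c\beta/J^2$, this contributes at most $\frac1J(\eta^2|\nabla a|^2/a+a|\nabla\eta|^2)$. Elsewhere $\beta\le C_J\sqrt\vartheta$. Since $|\nabla b|^2\le C(1+V)$, the contribution is then bounded by the last term of \eqref{eq:steep}, provided $J\ge2N_0+2$. This proves \eqref{eq:steep}. A standard cut-off and Lemma~\ref{lem:err} give \eqref{eq:cacc2}.
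\end{proof}

\section{Selection of center and scale}\label{sec:selection}

By Proposition~\ref{prop:persist}, the error in \eqref{eq:cacc2} is at most comparable to the main term. We now find a ball in which, for each direction, either the error is negligible or the weight is almost constant along the sheets.

\begin{lem}\label{lem:sel}
Let $J$ be large and $\gamma>0$. There are pairs $(x,r)$, with $x\in\cX_1$ and $r$ arbitrarily large, such that the following holds for every $e\in\cN$. Write $B_s=B_s(x)$ and $\bA_e:=\int_{B_r}a_e$. Then, for all dyadic $s\ge1$,
\begin{equation}\label{eq:reg}
N(B_{sr})\le s^DN(B_r),\qquad\int_{B_{sr}}a_e\le s^D\bA_e,\qquad r^2N(B_r)\le C_J\bA_e ,
\end{equation}
and one of the following alternatives holds:
\[
(\alpha)\quad r^2N(B_r)\le\gamma\bA_e;\qquad\qquad(\beta)\quad r\int_{B_{Jr}}a_e\omega_e\le C_J\gamma\bA_e .
\]
The constant $C_J$ does not depend on $\gamma$.
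\end{lem}

\begin{proof}
\noindent\textbf{Step 1:} For $x\in\cX_1$ let $\Theta(r):=N(B_r)\prod_{e\in\cN}\int_{B_r}a_e$. By Lemma~\ref{lem:dens}, $c_J\le\Theta(r)\le C_Jr^{D/4}$ for $r\ge1$. Call a dyadic $r\ge1$ \emph{regular} for $x$ if $\Theta(sr)\le s^D\Theta(r)$ for all dyadic $s\ge1$. The indices $i\in[0,I]$ for which $2^i$ is not regular are covered by disjoint intervals $[i,i')$, with $i\le I$, on which $\log_2\Theta(2^{\,\cdot})$ increases by more than $D(i'-i)$. Their total length $T$ satisfies $DT\le\frac D4(I+T)+C_J$. So for large $I$, at least half of the radii $1,2,\dots,2^I$ are regular.

Each factor of $\Theta$ is nondecreasing. Hence a regular radius satisfies the first two bounds in \eqref{eq:reg}. If it is large, it satisfies the third by Proposition~\ref{prop:persist}.

\medskip\noindent\textbf{Step 2:} Let $\Lambda_0$ be large, depending on $J$ and $\gamma$. Call $(x,r)$ \emph{bad} for $e$ if
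\[
\cE_e(B_{5Jr}(x))\le\Lambda_0N(B_{Jr}(x))\qquad\text{and}\qquad\frac1r\int_{B_{Jr}(x)\cap\{\omega_e>\gamma/r\}}a_e\omega_e>\gamma N(B_{Jr}(x)).
\]
Suppose $r$ is large and regular, and $(x,r)$ is not bad for $e$. If the first inequality fails, then \eqref{eq:cacc2} and \eqref{eq:reg} give $\Lambda_0N(B_r)\le C_J(r^{-2}\bA_e+N(B_r))$. This implies $(\alpha)$ for $\Lambda_0$ large. If the second inequality fails, then \eqref{eq:reg} gives $(\beta)$.

It remains to count the bad pairs. Since $N$ has polynomial growth, there are arbitrarily large $R$ with $0<N(B_{2R}(0))\le2^DN(B_R(0))$. Consider the bad pairs with $x\in\cX_1\cap B_R(0)$ and dyadic $r\in[1,R/J]$, and let $U$ be the union of the corresponding balls $B_{Jr}(x)$. By Vitali's lemma, $\cE_e(U)\le\Lambda_0N(B_{2R}(0))$. For each $r$ we have $\sum_{x\in\cX_1}\mathbf 1_{B_{Jr}(x)}/N(B_{Jr}(x))\le C$, as one sees by covering a ball of radius $Jr$ with balls of radius $Jr/2$. So the number of these bad pairs is at most
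\[
\frac C\gamma\sum_r\frac1r\int_{U\cap\{\omega_e>\gamma/r\}}a_e\omega_e\le\frac C{\gamma^2}\cE_e(U)\le\frac{C\Lambda_0}{\gamma^2}N(B_R(0)).
\]
Summing over $e\in\cN$, we find $x\in\cX_1\cap B_R(0)$ with at most $C\Lambda_0\gamma^{-2}$ bad radii. This bound does not depend on $R$, so Step 1 provides the required $r$.
\end{proof}

\section{Proofs of Theorems \ref{thm:stable} and \ref{thm:mono}}\label{sec:end}

We must reach a contradiction from \eqref{H} and $\cX\ne\varnothing$. For each $J$, apply Lemma~\ref{lem:sel} with $\gamma$ so small, and then $r=r_J$ so large, that all terms of the form $C_J\gamma$ or $C_Jr^{-2}$ below tend to zero as $J\to\infty$. Let $x_J$ be the center. Along a subsequence, each $e\in\cN$ satisfies the same alternative for all $J$.

Push forward $\bA_e^{-1}a_e\,dx$ by the map $x\mapsto((x-x_J)/r,\,p(x))$. By \eqref{eq:reg}, a subsequence converges to a nonzero Radon measure $\mathfrak m_e$ on $\R^n\times\{|p|\le1\}$. The part of $B_{Jr}(x_J)$ within distance $J$ of $\cX$ has normalized mass at most $C_Jr^{-2}$, and $v\le CJ^{-2}$ on the rest. So $\mathfrak m_e$ is supported in $\{|p|=1,\ \sigma_e(p)\ge k\}$.

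\begin{lem}\label{lem:planes}
We have $\mathfrak m_e=\int(w_\Pi\,\cH^m|_\Pi)\otimes\delta_{\nu(\Pi)}\,d\pi_e(\Pi)$, where $\pi_e$ is a measure on oriented affine hyperplanes and $\nu(\Pi)$ is the normal of $\Pi$. For $\pi_e$-a.e.\ $\Pi$, the function $w_\Pi$ is subharmonic, and it is positive $\cH^{m-1}$-a.e.\ on every $(m-1)$-plane in $\Pi$.
\end{lem}

\begin{proof}
Let $P:=I-p\otimes p$. We claim that, for all $\xi\in\R^n$ and all smooth $f(x,p)\ge0$ with compact support,
\begin{equation}\label{eq:montel}
\int\big(P:D_x^2f+2P\xi\cdot\nabla_xf+|P\xi|^2f\big)\,d\mathfrak m_e\ge0 .
\end{equation}
Vector fields of the form $PY$ are tangent to $\partial\Omega$, so they can be integrated by parts without boundary terms. In case $(\beta)$ this gives $\int P:D_xY\,d\mathfrak m_e=0$ for every test field $Y(x,p)$, and \eqref{eq:montel} follows.

Consider case $(\alpha)$, and write $a=a_e$, $\bA=\bA_e$. By \eqref{eq:cacc2}, for fixed $R$,
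\begin{equation}\label{eq:final}
\cE_e(B_{Rr}(x_J))\le C_R\bA r^{-2},\qquad\int_{B_{Rr}(x_J)}a|D^2u|^2=o(\bA r^{-2}).
\end{equation}
By approximation we may assume $f=\zeta^2$ with $\zeta$ smooth. In \eqref{eq:steep} take $\eta:=\zeta((x-x_J-up)/r,\,p)$, so that $\nabla\eta=r^{-1}P\nabla_x\zeta+O(|D^2u|)$. By Lemma~\ref{lem:err} and $(\alpha)$, the right-hand side of \eqref{eq:steep} is $o(\bA r^{-2})$. We use $|\nabla a|^2/a\ge2r^{-1}P\xi\cdot\nabla a-r^{-2}|P\xi|^2a$. By \eqref{eq:final} and Cauchy--Schwarz, we may then discard the terms that contain $D^2u$ and replace $\varrho$ by $2$. This gives
\[
\frac1r\int\nabla a\cdot P(\nabla_xf+2f\xi)-\frac1{r^2}\int a|P\xi|^2f\le o(\bA r^{-2}).
\]
Integrating by parts and letting $J\to\infty$, we obtain \eqref{eq:montel}.

Now disintegrate $\mathfrak m_e$ with respect to $(p,x\cdot p)$, which labels oriented hyperplanes. Functions of these variables commute with the operator in \eqref{eq:montel}. So, for almost every $\Pi$, the conditional measure is a function $w_\Pi\not\equiv0$ such that $e^{-\xi\cdot x}w_\Pi$ is subharmonic on $\Pi$ for every $\xi$. By the classical criterion of Montel and Rad\'o, $\log w_\Pi$ is subharmonic. (Mollify, and minimize $\Delta w-2\xi\cdot\nabla w+|\xi|^2w$ over $\xi$.) Hence the zero set of $w_\Pi$ is polar, and in particular $\cH^{m-1}$-null.
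\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:stable} and~\ref{thm:mono}]
Take $e^1\in\cN$ and a normal $\nu_1$ that occurs in the support of $\mathfrak m_{e^1}$. Choose $e^2\in\cN$ with $\sigma_{e^2}(\nu_1)<k$, and a normal $\nu_2$ that occurs in the support of $\mathfrak m_{e^2}$. Since $\sigma_{e^2}(\nu_2)\ge k$, we have $\nu_2\ne\pm\nu_1$. Fix $\kappa\le\frac1{100}$ with $|\nu_1\pm\nu_2|\ge20\kappa$, and smooth functions $\psi_i$ supported in $B_\kappa(\nu_i)$ with $\psi_i(\nu_i)=1$. Then
\[
\tilde a_i:=a_{e^i}\,\psi_i(p)^2,\qquad i=1,2,
\]
are $\kappa$-weights in directions $\nu_i$. We show that they are spread in a common ball.

Let $\mu_i$ be the projection of $\psi_i^2\mathfrak m_{e^i}$ to $\R^n$. In case $(\alpha)$, let $\mathfrak E_i$ be a limit of the rescaled measures $r^2\cE_{e^i}/\bA_{e^i}$, which is a Radon measure by \eqref{eq:final}. In case $(\beta)$, let $\mathfrak E_i:=0$. By \eqref{eq:young} in the first case, and directly in the second, there is $C_\kappa$ such that the inequality
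\begin{equation}\label{eq:good}
\mu_i(B_s(y))>C_\kappa s^2\,\mathfrak E_i(B_{2L_\kappa s}(y))
\end{equation}
implies that $\tilde a_i$ is spread in $B_{sr}(x_J+ry)$ for all large $J$.

Let $\Pi_1$ and $\Pi_2$ be hyperplanes that contribute to $\mu_1$ and $\mu_2$. They are transversal, and by Lemma~\ref{lem:planes}, $w_{\Pi_1}w_{\Pi_2}>0$ almost everywhere on $\Pi_1\cap\Pi_2$. If $z\in\Pi_1\cap\Pi_2$ and $|y-z|<s/2$, the mean value inequality gives $\int_{\Pi_i\cap B_s(y)}w_{\Pi_i}\ge cs^mw_{\Pi_i}(z)$. We integrate over the tube of radius $s/2$ around $\Pi_1\cap\Pi_2$, and then over $\Pi_1$ and $\Pi_2$. For some large $R$, some $c_*>0$, and all $s<1$, we obtain
\begin{equation}\label{eq:inter}
\int_{\{y\in\R^n:\,|y|<R\}}\mu_1(B_s(y))\,\mu_2(B_s(y))\,dy\ge c_*s^{2m+2}=c_*s^{2n}.
\end{equation}
The mean value inequality also gives $\mu_i(B_s(y))\le C_Rs^m$ for $|y|<R$. Hence the points $y$ where \eqref{eq:good} fails for $i=1$ or $i=2$ contribute at most $Cs^m\cdot s^2\cdot s^n=Cs^{2n+1}$ to \eqref{eq:inter}. For small $s$, there is therefore a point $y$ where \eqref{eq:good} holds for both $i$.

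So $\tilde a_1$ and $\tilde a_2$ are spread in the same ball, contradicting Lemma~\ref{lem:cross}. Thus $\cX=\varnothing$. As observed after Lemma~\ref{lem:decay}, both theorems follow.
\end{proof}

\appendix
\section{Results on stable minimal hypersurfaces}\label{app}

We use the following two theorems.

\begin{thm}[{Hong--Li--Wang \cite[Theorem 1.1]{HLW}}]\label{thm:HLW}
Every smooth, connected, complete, two-sided stable minimal immersion $M^6\to\R^7$ is flat.
\end{thm}

\begin{thm}[Wickramasekera \cite{Wic}]\label{thm:W}
Consider a stationary integral $m$-varifold in an open subset of $\R^{m+1}$, with stable regular part and $\cH^{m-1}$-null singular set. Its singular set is empty if $m\le6$, and discrete if $m=7$. Its tangent cones have the same properties, and the rescalings converge smoothly, possibly with multiplicity, near every regular point of the cone.
\end{thm}

In the rest of the appendix $m\in\{6,7\}$, and integrals are taken with respect to $\cH^m$.

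\begin{lem}\label{lem:bern}
\emph{(a)} A two-sided admissible hypersurface $M$ satisfies $|A|(x)\le C/R$ whenever its intrinsic ball of radius $R$ around $x$ is precompact. In particular, it is flat if it is complete.

\emph{(b)} Suppose that a stationary integral varifold is smooth and embedded, with admissible components, outside a closed set of finite $\cH^{m-2}$ measure. Then its support is smooth and embedded.
\end{lem}

\begin{proof}
We first recall a classical remark. Let a minimal cone in $\R^8$ be smooth and embedded away from $0$, and be there a smooth limit of admissible hypersurfaces. Then it is a hyperplane. Indeed, its link is connected, so $\nu\cdot e_*$ vanishes either nowhere or everywhere. In the first case, integrating the Jacobi equation over the link gives $A=0$. In the second case the cone is invariant under translations along $e_*$, so it is smooth at $0$.

(b) The exceptional set has zero capacity, so the whole regular part is stable. For $m=6$ we conclude by Theorem~\ref{thm:W}. For $m=7$, all tangent cones are flat by the remark, and Theorem~\ref{thm:W} applies again.

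(a) By point picking, it suffices to show that $M$ is flat if it is complete with bounded curvature. For $n=7$ this is Theorem~\ref{thm:HLW}. If $n=8$ and $e_*$ is tangent to $M$, then $M=M'\times\R$ with $M'$ stable in $\R^7$, and the same theorem applies.

Suppose finally that $M$ is a graph over $U\subset e_*^\perp$, and let $x\in\partial U$. Vertical translates of $M$, based above points that tend to $x$, subconverge to a complete admissible hypersurface through $x$. Its tangent plane at $x$ is vertical, since otherwise $x\in U$. So it is a hyperplane $\Pi\times\R$. We have $\Pi\cap U=\varnothing$, because the function defining $M$ has oscillation at least $1$ near every point of $\Pi$. Thus $U$ has a supporting hyperplane at each boundary point, and it is convex. The usual calibration in $U\times\R$ shows that $M$ is area minimizing, with Euclidean area growth. It is therefore properly embedded and bounds a set. By the remark, its tangent cones at infinity are hyperplanes of multiplicity one. So $M$ is flat.
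\end{proof}

In the next two lemmas, $S\subset B_1$ is a relatively closed set that can be covered by $o(s^{4-m})$ balls of radius $s$, as $s\to0$. The first is a local and quantitative form of the one-end theorem of \cite{CSZ}.

\begin{lem}[Separation]\label{lem:sep}
Let $\Sigma\subset B_1\setminus S$ be a minimal hypersurface that satisfies the stability inequality. Assume that every divergent path of finite length in $\Sigma$ tends to $S\cup\partial B_1$. Let $\phi\in H^1(\Sigma)$ be locally Lipschitz with values in $[0,1]$, and assume that its support meets each $\overline B_r$, $r<1$, in a compact subset of $\Sigma$. If
\[
a:=\int_\Sigma|\nabla\phi|^2+\cH^m(\{0<\phi<1\})
\]
is smaller than a dimensional constant, then $\int_{\Sigma\cap B_{1/2}}|\phi-\mathbf 1_E|^2\le Ca$ for some union $E$ of components of $\Sigma\cap B_{1/2}$.
\end{lem}

\begin{proof}
Let $B^i$ be the ball of radius $(1+2^{-i})/2$. Let $\mathcal F_i$ be the closure in $H^1(\Sigma\cap B^i)$ of the locally Lipschitz functions whose support is compact over compact subsets of $B^i$. Starting from $\phi_0=\phi$, we construct $\phi_i\in\mathcal F_i$ with values in $[0,1]$. Let $a_i$ be the quantity $a$ for $\phi_i$ in $B^i$.

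Let $w$ minimize the Dirichlet energy in $\phi_i+H^1_0(\Sigma\cap B^i)$. Then $w\in\mathcal F_i$ is harmonic, $0\le w\le1$, and $\int|\nabla w|^2\le a_i$. The Poincar\'e inequality, which follows from $\Delta|x|^2=2m$, gives $\int|w-\phi_i|^2\le Ca_i$. Hence
\begin{equation}\label{eq:vol}
\cH^m\big(\{\tfrac14<w<\tfrac34\}\big)\le Ca_i .
\end{equation}

\noindent\textbf{Step 1:} We claim that $g:=|\nabla w|$ satisfies
\begin{equation}\label{eq:csz}
\Big(\int(g\eta)^{\frac{2m}{m-2}}\Big)^{\frac{m-2}m}\le C\int g^2|\nabla\eta|^2\qquad\text{for all }0\le\eta\in C^{0,1}_c(B^i).
\end{equation}
By Bochner's formula and the Gauss equation, $g\Delta g\ge-\frac{m-1}m|A|^2g^2$. With stability, this gives $\int|\nabla(g\eta)|^2\le m\int g^2|\nabla\eta|^2$ when $\eta$ has compact support in $\Sigma\cap B^i$. The Michael--Simon inequality \cite{MS} then yields \eqref{eq:csz} for such $\eta$. Since $g\in L^2$ and $\Sigma$ is complete away from $S\cup\partial B_1$, intrinsic cut-offs extend it to ambient functions $\eta$ that vanish near $S$.

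To remove this restriction, note that $w\eta\in H^1_0$ for every ambient cut-off $\eta$. So Caccioppoli's inequality holds for $w$ in ambient balls. For the same reason, $w^2$ is weakly subharmonic against ambient test functions, and $\int\Div_\Sigma(w^2Y)=0$ for ambient test fields $Y$. The usual proof of the monotonicity formula then gives $\int_{B_s(y)}w^2\le Cs^m$, locally uniformly in $B^i$, with $C$ depending on $w$. Thus $\int_{B_s(y)}g^2\le Cs^{m-2}$. Cutting off near $S$ at scale $s$ therefore costs $s^{-2}\cdot o(s^{4-m})\cdot s^{m-2}=o(1)$. This proves \eqref{eq:csz}.

\medskip\noindent\textbf{Step 2:} Let $\phi_{i+1}:=\min\{1,(3w-1)_+\}$ on $\Sigma\cap B^{i+1}$. By H\"older's inequality, \eqref{eq:vol}, and \eqref{eq:csz}, its energy is at most $C4^ia_i^{1+2/m}$. The Michael--Simon inequality, applied to a cut-off times $(\frac14-|w-\frac12|)_+$, gives $\cH^m(\{0<\phi_{i+1}<1\})\le(C4^ia_i)^{m/(m-2)}$. Hence $a_{i+1}\le C^{i+1}a_i^{1+2/m}$, and $a_i\le4^{-i}a$ if $a$ is small.

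Finally, $\phi_{i+1}$ and $\phi_i$ differ only on $\{0<\phi_i<1\}\cup\{|w-\phi_i|>\frac14\}$, which has measure at most $Ca_i$. So $\phi_i$ converges in $L^2(\Sigma\cap B_{1/2})$ to a locally constant function with values in $\{0,1\}$, at distance at most $C\sqrt a$ from $\phi$.
\end{proof}

\begin{lem}\label{lem:area}
A properly embedded minimal hypersurface $M$ of $B_1\setminus S$ has locally finite area in $B_1$, and it is stationary in $B_1$.
\end{lem}

\begin{proof}
Let $\Psi_s(x):=\sum_y(1+|x-y|^2/s^2)^{1-m/2}$, where $y$ ranges over an $s$-net of $S$. This function is superharmonic on $M$. On $B_s(S)$ it satisfies $\Psi_s\ge c$ and $-\Delta\Psi_s\ge cs^{-2}$. The net has at most $Cs^{4-m}$ points, so $\Psi_s\to0$ smoothly away from $S$. Since these points are $s$-separated, we also have $s^2\sup\Psi_s\le Cs^{2-3(m-4)/n}\to0$.

For $r<1$ and small $s,s'$, the function $\psi:=(r^2-|x|^2-Cs^2\Psi_s-C\Psi_{s'})_+$ has compact support in $M$. On $\{\psi>0\}$ we have $\Delta\psi\ge1$ in $B_s(S)$, and $\Delta\psi\ge-2m$ elsewhere. Since $\int_{\{\psi>0\}}\psi\Delta\psi\le0$,
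\[
\int_{M\cap B_s(S)}\psi\le2m\,\cH^m\big(M\cap B_r\setminus B_s(S)\big)<\infty .
\]
Letting $s'\to0$ shows that the area is locally finite.

The functions $\eta_s:=(1-C\Psi_s)_+$ vanish near $S$ and are subharmonic on $M$. By Caccioppoli's inequality, $\nabla\eta_s$ is locally bounded in $L^2$. It tends to zero pointwise, hence locally in $L^1$. Multiplying test fields by $\eta_s$ shows that $M$ is stationary in $B_1$.
\end{proof}

\end{document}
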